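\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbT}{\mathbb T}
\newcommand{\fg}{\mathfrak g}
\newcommand{\ft}{\mathfrak t}
\newcommand{\Aff}{{\rm Aff}}
\newcommand{\dif}{{\rm d}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\Proof}{{\bf Proof}}
\newcommand{\Remark}{{\it Remark}}
\newcommand{\QED}{\hfill $\square$\vspace{2mm}}

\begin{document}

\title[Integrality and convexity]{Integrality and the global convexity of momentum maps \\
{\it Intégralité et convexité globale des applications moment}}
\author{Claude}
\date{Autonomous unpublished manuscript}

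\keywords{integral affine structure, proper groupoid, momentum map, convexity, Weyl alcove}
\subjclass{53D20, 53C15, 58H05}

\begin{abstract}
We prove that a compact integral affine orbifold with locally convex rational boundary has a finite covering which fibers over a convex polytope, with connected fibers that have no boundary. Nothing is assumed about completeness, monodromy or the fundamental group. This gives a global convexity theorem for every compact Hamiltonian space of every proper quasi-symplectic groupoid. For instance, if the momentum map meets a point with semisimple isotropy, then the transverse space is a convex polytope modulo a finite group. We also show that, when the orbit space of the groupoid is compact, the root systems of all its isotropy groups come from a single finite union of affine Dynkin diagrams. Finally, a closed symplectic manifold with a locally toric fibration is toric as soon as one fiber is a point.

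\vspace{4mm}

\noindent {\sc Résumé}. {\it Tout orbifold affine entier compact, à bord rationnel localement convexe, admet un revêtement fini qui fibre sur un polytope convexe, à fibres connexes et sans bord. On en déduit un théorème de convexité globale, sans hypothèse de complétude ni de monodromie, pour les espaces hamiltoniens compacts des groupoïdes quasi-symplectiques propres.}
\end{abstract}

\maketitle

\section{Introduction}

There are two parts to this paper. Section 2 is about affine geometry. It deals with compact spaces which look locally like rational convex polyhedra, and whose changes of charts lie in $GL(n,\bbZ)\ltimes\bbR^n$. If such a space has global affine coordinates, then it is a convex polytope, by the local-to-global principle of convexity \cite{CDM,HNP,Zung}. If the coordinates have infinite monodromy, one has to pass to a noncompact covering. There the developing map has no reason to be proper, and the principle gives nothing. Our main result, the \emph{structure theorem} (Theorem \ref{thm:structure}), covers all cases. It says that a finite covering of the space is a bundle over a convex polytope, that the fibers are connected, and that the boundary of the space is the preimage of the boundary of the polytope. So a single vertex forces the space to be a polytope modulo a finite group. The reason is arithmetic. An integral affine function which decreases along a lattice vector decreases by at least $1$, so its rate of descent cannot degenerate, however large the monodromy is. This leads to a \emph{connectivity theorem} for level sets (Theorem \ref{thm:connectivity}), which takes the place of completeness.

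Section 3 is about momentum maps. Following a program of Weinstein \cite{Weinstein}, Zung \cite{Zung} placed the convexity theorems of Atiyah \cite{Atiyah}, Guillemin--Sternberg \cite{GS}, Kirwan \cite{Kirwan} and Alekseev--Malkin--Meinrenken \cite{AMM} in the common setting of Xu's quasi-symplectic groupoids \cite{Xu}. He proved that the momentum maps of proper groupoids are affine and locally convex. His global theorems require in addition that the monodromy be trivial or finite, or that a covering of the orbit space embed in $\bbR^n$ as a closed or convex set. We prove a global theorem with no such hypothesis, and with no condition on the isotropy groups (Theorem \ref{thm:momentum}). It attaches a convex polytope to every compact Hamiltonian space. For the orbit space of the groupoid itself, when that space is compact, the polytope turns out to be a product of Weyl alcoves (Theorem \ref{thm:alcove}).

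One question is left open here. The fibers over the polytope are closed integral affine orbifolds, and we do not prove that they are geodesically complete. Their completeness is the question raised by the Markus conjecture (see \cite{FGH,DGH}). What we show is that it is the only remaining obstacle to the convexity of the whole universal covering, and that the polytope exists regardless of it.

\section{Integral affine manifolds with convex boundary}

\subsection{The structure theorem} \hfill

Write $\Aff_n=GL(n,\bbZ)\ltimes\bbR^n$. An affine function on $\bbR^n$ is {\bf integral} if its linear part has integer coefficients; the constant term is arbitrary. A {\bf rational polyhedron} is a subset of $\bbR^n$ with nonempty interior which is defined by finitely many inequalities $\ell\geq 0$ with $\ell$ integral. It may be all of $\bbR^n$. A compact one is a {\bf rational polytope}. The tangent cone of a rational polyhedron at any point is generated by finitely many vectors of $\bbZ^n$.

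\begin{defn}\label{def:developed}
A {\bf developed space} of dimension $n$ is a triple $(Y,D,\Pi)$, where: \\
i) $Y$ is a connected Hausdorff space, and $D:Y\to\bbR^n$ is a map which sends some open neighborhood of each point homeomorphically onto a relatively open subset of a rational polyhedron; \\
ii) $\Pi$ is a discrete group which acts properly on $Y$ with compact quotient; \\
iii) there is a homomorphism $h:\Pi\to\Aff_n$ such that $D\circ\gamma=h(\gamma)\circ D$ for all $\gamma\in\Pi$.
\end{defn}

The quotient $Y/\Pi$ is what we mean by a compact integral affine orbifold with convex boundary. If $X$ is a compact connected manifold with charts in rational polyhedra and changes of charts in $\Aff_n$, then its universal covering, its developing map and its fundamental group form a developed space.

The {\bf boundary} $\partial Y$ consists of the points where the tangent cone is not $\bbR^n$. A {\bf vertex} is a point where the tangent cone contains no line. An {\bf integral function} on $Y$ is a function $\ell\circ D$ with $\ell$ integral. We do not ask it to be $\Pi$-invariant, and in general it is not proper.

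\begin{thm}[Connectivity theorem]\label{thm:connectivity}
Let $f$ be an integral function on a developed space $Y$. For every closed interval $I\subset\bbR$, which may be a point or unbounded, the set $f^{-1}(I)$ is path-connected or empty. Every local minimum of $f$ is a global minimum.
\end{thm}

The main result of the paper is the following.

\begin{thm}[Structure theorem]\label{thm:structure}
Let $(Y,D,\Pi)$ be a developed space of dimension $n$. There are a rational linear subspace $W\subset\bbR^n$ and a rational polytope $\Delta\subset\bbR^n/W\cong\bbR^k$ with the following properties, where $q:\bbR^n\to\bbR^k$ is the projection and $\pi=q\circ D$. \\
i) $D$ is a local homeomorphism from $Y$ to $q^{-1}(\Delta)$. Moreover $\pi(Y)=\Delta$ and $\partial Y=\pi^{-1}(\partial\Delta)$. \\
ii) The group $\Pi'=\{\gamma\in\Pi \ | \ \pi\circ\gamma=\pi\}$ is a normal subgroup of $\Pi$ of index at most $3^{k^2}$. \\
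iii) Each fiber $Y_x=\pi^{-1}(x)$ is a connected integral affine manifold without boundary, of dimension $n-k$, on which $\Pi'$ acts properly with compact quotient. \\
iv) For any $x_0\in\Delta$ there is a $\Pi'$-equivariant homeomorphism $Y\cong\Delta\times Y_{x_0}$ which takes $\pi$ to the first projection.
\end{thm}

\Remark. For trivial linear holonomy, Theorem \ref{thm:structure} is the affine content of the convexity theorems of Benoist \cite{Benoist} and Giacobbe \cite{Giacobbe} for symplectic actions which are not Hamiltonian. For surfaces with Delzant corners it is contained in the list of Leung and Symington \cite{LS}. Integral affine manifolds with Delzant corners in higher dimension are studied by Fernandes and Mol \cite{FM}.

\Remark. Theorem \ref{thm:connectivity} is modeled on Atiyah's connectivity theorem \cite{Atiyah}. The estimate behind it is a Palais--Smale condition. The use of this condition for the linear components of a local diffeomorphism appears in the work of Nollet and Xavier \cite{NX} on global inversion. There it is a hypothesis on all real components. Here it holds automatically, but only for the integral ones.

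The two theorems are proved in the next four subsections. We first draw some consequences.

\begin{cor}\label{cor:vertex}
If $Y$ has a vertex, then $D$ is a homeomorphism onto a rational polytope and $\Pi$ is finite. If moreover $\Pi$ acts freely, then it is trivial. In particular, a compact connected integral affine manifold with convex boundary and at least one vertex is a convex polytope.
\end{cor}

\Proof. Every tangent cone contains $W$, so $W=0$. Then $D=\pi$ is a local homeomorphism onto $\Delta$ with connected fibers, hence a homeomorphism. The group $\Pi$ acts properly on a compact space, so it is finite, and it fixes the barycenter. \QED

In general, $D$ is a homeomorphism onto the convex set $q^{-1}(\Delta)\cong\Delta\times\bbR^{n-k}$ if and only if all the fibers $Y_x$ are complete. Known completeness results then give the following.

\begin{cor}\label{cor:complete}
Suppose that $\Pi$ acts freely, and that either $n-k\leq 2$ or $\Pi$ is virtually nilpotent. Then $D$ is a homeomorphism onto $q^{-1}(\Delta)$.
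\end{cor}

\Proof. Each $Y_x/\Pi'$ is a closed affine manifold whose holonomy preserves volume. In both cases this holonomy is virtually nilpotent, since a closed affine surface is a torus or a Klein bottle \cite{Benzecri}. A closed affine manifold with nilpotent holonomy and parallel volume is complete \cite[Theorem A]{FGH}. Applying this to a finite covering, we see that $D:Y_x\to q^{-1}(x)$ is a covering map. It is bijective because $Y_x$ is connected. \QED

\begin{example}
The Möbius band $\bbR\times[-1,1]$ modulo $(x,y)\mapsto(x+1,-y)$ shows that the passage to $\Pi'$ is needed. The annulus $\bbR\times[1,2]$ modulo $(x,y)\mapsto(x+y,y)$ has infinite linear monodromy, and its fibers are circles of different lengths. So the product in iv) is not an affine product.
\end{example}

\begin{example}
Integrality cannot be dropped. Let $Y$ be a closed sector of angle $3\pi/2$ in $\bbR^2\setminus\{0\}$, bounded by two coordinate rays, and let $\Pi$ be generated by the dilation by $2$. The quotient is compact and locally convex, and the holonomy lies in $GL(2,\mathbb Q)$. But the coordinate which vanishes on a boundary ray has a local extremum there which is not global. Both theorems fail.
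\end{example}

\subsection{A uniform error bound} \hfill

The next lemma is an error bound of Hoffman's type \cite{Hoffman}, with the usual proof by penalization. What matters to us is that the constant does not depend on $\ell$.

\begin{lem}\label{lem:hoffman}
Let $Q\subset\bbR^n$ be a rational polytope. There is a constant $c$ with the following property. If $\ell$ is an integral affine function, $J$ is a closed interval which meets $\ell(Q)$, and $y\in Q$, then there is $z\in Q$ such that
$$\ell(z)\in J,\qquad |z-y|\leq c\,\dist(\ell(y),J).$$
\end{lem}

\Proof. The polytope has finitely many different tangent cones. Choose finitely many integer generators for each of them, and let $C>0$ be a bound for their lengths.

If $\ell(y)\in J$, take $z=y$. Otherwise, after changing signs if necessary, we have $\ell(y)>b=\max J$. Let $z$ be a point of $Q$ which minimizes
$$g(z)=\max(\ell(z)-b,\,0)+\frac{|z-y|}{2C}.$$
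Suppose that $\ell(z)>b$. Since $\ell(Q)$ meets $J$, the point $z$ does not minimize $\ell$ on $Q$. Hence $\dif\ell(v)<0$ for one of the chosen generators $v$ of the tangent cone at $z$. This number is an integer, so $\dif\ell(v)\leq-1$. For small $t>0$ we get $z+tv\in Q$ and $g(z+tv)\leq g(z)-t+t/2$, a contradiction.

Thus $\ell(z)\leq b$, and the inequality $g(z)\leq g(y)$ gives $|z-y|\leq 2C(\ell(y)-b)$. Finally, replace $z$ by the point of the segment $[y,z]$ where $\ell=b$. \QED

From now until the end of Section 2 we fix a developed space $(Y,D,\Pi)$. A function on $Y$ is called smooth if it is locally the pull-back of a smooth function on $\bbR^n$. Since the action is proper and cocompact, there is a smooth compactly supported function $\chi\geq0$ whose $\Pi$-translates add up to $1$. Averaging the pull-back of the Euclidean metric with $\chi$, we get a $\Pi$-invariant Riemannian metric on $Y$. Let $d$ be its length distance. It defines the topology of $Y$, and it is complete by cocompactness.

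Each point of $Y$ has a compact neighborhood which $D$ maps homeomorphically onto a rational polytope: intersect the local polyhedron with a small cube. Choose finitely many such sets $B_1,\dots,B_N$ such that the translates of their interiors in $Y$ cover $Y$. We call the translates $\gamma B_j$ {\bf cells}. Two points of a cell are joined by a straight segment in that cell, and integral functions are affine along this segment. By cocompactness there is $\rho>0$ such that every open ball of radius $\rho$ in $Y$ lies in a cell.

\begin{lem}\label{lem:cells}
There is a constant $\kappa>0$ with the following property. If $B$ is a cell, $f$ is an integral function, $J$ is a closed interval which meets $f(B)$, and $y\in B$, then there is $z\in B$ such that
$$f(z)\in J,\qquad d(y,z)\leq\kappa\,\dist(f(y),J).$$
\end{lem}

\Proof. On each $B_j$, the distance $d$ is at most a constant times the Euclidean distance. So Lemma \ref{lem:hoffman} gives the result for $B_1,\dots,B_N$. For a cell $\gamma B_j$, apply this to the function $f\circ\gamma$ on $B_j$. That function is again integral, because $h(\gamma)\in\Aff_n$, and $\gamma$ is an isometry. \QED

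\subsection{Proof of Theorem \ref{thm:connectivity}} \hfill

For $t\geq0$, let $I_t$ be the closed $t$-neighborhood of $I$ in $\bbR$. Put $\varepsilon=\rho/(4\kappa)$, and fix $a,b\in f^{-1}(I)$. The space $Y$ is path-connected, so $a$ and $b$ are joined by a path in $f^{-1}(I_t)$ for some $t$. We will show that they are then joined by a path in $f^{-1}(J)$, where
$$J=I_{\max(t-\varepsilon,\,0)}.$$
After finitely many repetitions we obtain a path in $f^{-1}(I)$.

Choose points $a=y_0,y_1,\dots,y_m=b$ on the given path with $d(y_i,y_{i+1})\leq\rho/4$. They satisfy $\dist(f(y_i),J)\leq\varepsilon$. We construct by induction points $z_i\in f^{-1}(J)$ with
\begin{equation}\label{eqn:chain}
d(y_i,z_i)\leq\kappa\,\dist(f(y_i),J)\leq\rho/4 ,
\end{equation}
starting from $z_0=a$. Given $z_i$, let $B$ be a cell which contains the ball of radius $\rho$ about $y_i$. Then $B$ contains $z_i$ and $y_{i+1}$. In particular $f(B)$ meets $J$, so Lemma \ref{lem:cells} provides a point $z_{i+1}\in B\cap f^{-1}(J)$ which satisfies (\ref{eqn:chain}). The segment from $z_i$ to $z_{i+1}$ in $B$ lies in $f^{-1}(J)$. Since $f(b)\in J$, inequality (\ref{eqn:chain}) gives $z_m=b$. These segments form the required path.

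Now suppose that $f$ has a local minimum with value $c$. Let $E$ be the set of all points where $f$ has a local minimum with this value. It is open in $f^{-1}((-\infty,c])$. It is also closed. Indeed, if $z$ lies in the closure of $E$, then a cell with $z$ in its interior contains a point of $E$. A local minimum of an affine function on a convex set is a global one, so $f\geq c$ on this cell, and $z\in E$. As $f^{-1}((-\infty,c])$ is connected, it is equal to $E$. Therefore $f\geq c$ on $Y$. \QED

\subsection{Construction of the polytope} \hfill

Let $\mathcal L$ be the set of all integral affine functions $\ell$ on $\bbR^n$ such that $\ell\circ D\geq0$ on $Y$. Put
$$\Omega=\bigcap_{\ell\in\mathcal L}\{\ell\geq0\},\qquad W=\bigcap_{\ell\in\mathcal L}\ker\dif\ell .$$
Then $\Omega$ is a closed convex set which contains $D(Y)$ and is invariant under $h(\Pi)$, and $W$ is a rational subspace.

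\begin{lem}\label{lem:etale}
The map $D:Y\to\Omega$ is a local homeomorphism. Near each point of $D(Y)$, the set $\Omega$ is defined by finitely many inequalities $\ell\geq0$ with $\ell\in\mathcal L$.
\end{lem}

\Proof. Let $y\in Y$. The map $D$ identifies a neighborhood of $y$ with a neighborhood of $D(y)$ in a cone $C=\{\ell_1\geq0,\dots,\ell_r\geq0\}$, where the $\ell_i$ are integral and vanish at $D(y)$. Each $\ell_i\circ D$ has a local minimum at $y$. By Theorem \ref{thm:connectivity}, it follows that $\ell_i\in\mathcal L$. Hence $D(Y)\subset\Omega\subset C$, and so $\Omega$ and $C$ coincide near $D(y)$. \QED

Since $W$ is rational, the image of $\bbZ^n$ in $\bbR^n/W$ is a lattice. We use a basis of this lattice to identify $\bbR^n/W$ with $\bbR^k$. The functions in $\mathcal L$ descend to integral functions on $\bbR^k$, and $\Pi$ acts on $\bbR^k$ through $\Aff_k$. Put $\Delta=q(\Omega)$. This is a closed, convex, $\Pi$-invariant set with nonempty interior, and $\Omega=q^{-1}(\Delta)$. By the definition of $W$, it contains no line. By Lemma \ref{lem:etale}, the map $\pi:Y\to\Delta$ is open.

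\begin{lem}\label{lem:bounded}
The set $\Delta$ is compact.
\end{lem}

\Proof. We may assume that $k>0$. For $x\in\Delta$, consider the Macbeath region \cite{Macbeath} and its volume:
$$R(x)=\Delta\cap(2x-\Delta),\qquad v(x)={\rm vol}\,R(x).$$
Let $K\subset\bbR^k$ be compact and convex. The closed convex set $\Delta\cap(2K-\Delta)$ contains no half-line, since otherwise $\Delta$ would contain a line. So it is compact. Hence $v$ is finite, and it is upper semicontinuous by Fatou's lemma.

The elements of $\Aff_k$ preserve volume, so $v\circ\pi$ is $\Pi$-invariant. Therefore $v$ attains its maximum over $\pi(Y)$ at some point $x$. This maximum is positive, because $\pi(Y)$ meets the interior of $\Delta$.

Suppose that $\Delta$ is unbounded. Then there is a vector $u\neq0$ with $\Delta+\bbR_+u\subset\Delta$. Since $\pi(Y)$ is open in $\Delta$, it contains $x+tu$ for small $t>0$. If $z\in R(x)$ and $0\leq s\leq2t$, then $z+su\in\Delta$ and
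$$2(x+tu)-(z+su)=(2x-z)+(2t-s)u\in\Delta .$$
Thus $R(x+tu)\supset R(x)+[0,2t]u$. As $R(x)$ is a convex body, this gives $v(x+tu)>v(x)$, a contradiction. \QED

The group induced by $\Pi$ on $\bbR^k$ preserves the convex body $\Delta$, and so it fixes the barycenter. It is therefore isomorphic to a bounded subgroup of $GL(k,\bbZ)$. Such a subgroup is finite, and by Minkowski's lemma it embeds in $GL(k,\bbZ/3\bbZ)$. The kernel of the action on $\bbR^k$ is $\Pi'$. This proves ii).

It follows that $Y/\Pi'$ is compact. So $\pi(Y)$ is both open and closed in $\Delta$, and $\pi(Y)=\Delta$. By Lemma \ref{lem:etale} and compactness, finitely many inequalities from $\mathcal L$ define a polyhedron in which $\Delta$ is open and closed. This polyhedron is connected, so it equals $\Delta$. Hence $\Delta$ is a rational polytope. The equality $\partial Y=\pi^{-1}(\partial\Delta)$ follows from Lemma \ref{lem:etale}. This proves i).

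\subsection{End of the proof of Theorem \ref{thm:structure}} \hfill

Choose a linear right inverse $\sigma_0$ of $q$, and a smooth compactly supported function $\chi'\geq0$ on $Y$ whose $\Pi'$-translates add up to $1$. Put
$$\sigma(y)=\sum_{\gamma\in\Pi'}\chi'(\gamma^{-1}y)\ \dif h(\gamma)\circ\sigma_0 .$$
We have $q\circ h(\gamma)=q$ for $\gamma\in\Pi'$. So each $\sigma(y)$ is a right inverse of $q$, and $\sigma(\gamma y)=\dif h(\gamma)\circ\sigma(y)$ for $\gamma\in\Pi'$.

Given $y\in Y$ and $x\in\Delta$, put $u=x-\pi(y)$ and consider the differential equation
\begin{equation}\label{eqn:lift}
\frac{\dif}{\dif t}D(y_t)=\sigma(y_t)\,u,\qquad y_0=y,\qquad 0\leq t\leq1 .
\end{equation}
In a chart, extend $\sigma$ to a smooth family of right inverses of $q$ on an open subset of $\bbR^n$, and solve the equation there. The projection of the solution to $\bbR^k$ is $\pi(y)+tu$, which lies in $\Delta$. Hence the solution lies in $\Omega$, and by Lemma \ref{lem:etale} it is a path in $Y$ for a short time. Its speed for the invariant metric is bounded, because $\sigma$ is equivariant and $Y/\Pi'$ is compact. Since $d$ is complete, the solution exists on all of $[0,1]$. It is unique and depends continuously on $(y,x)$.

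Write $\tau(y,x)=y_1$. Reversing time in (\ref{eqn:lift}) shows that the maps
$$Y\to\Delta\times Y_{x_0},\quad y\mapsto(\pi(y),\tau(y,x_0)),\qquad \Delta\times Y_{x_0}\to Y,\quad(x,y)\mapsto\tau(y,x)$$
are inverse to each other. They are $\Pi'$-equivariant. This proves iv).

Since $Y$ is connected, iv) shows that every fiber is connected. By Lemma \ref{lem:etale}, $D$ is a local homeomorphism from $Y_x$ to the affine space $q^{-1}(x)$. So $Y_x$ is an integral affine manifold without boundary, with lattice $W\cap\bbZ^n$. It is closed in $Y$ and $\Pi'$-invariant, so the action on it is proper and cocompact. This proves iii). \QED

\section{Momentum maps}

Throughout this section $\Gamma\rightrightarrows P$ is a proper quasi-symplectic groupoid, with source map $s$ and target map $t$. Hamiltonian $\Gamma$-spaces are understood in the sense of Xu \cite{Xu} and have no boundary; they are called quasi-Hamiltonian in \cite{Zung}. The isotropy groups may be disconnected. Following \cite{Zung}, a compact Lie group is called {\bf coad-connected} if its coadjoint orbits are connected.

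\subsection{Action functions and transverse spaces} \hfill

For a compact Lie group $G$ with identity component $G^0$, let $\psi:\fg^*\to\ft^*_+$ be the $G^0$-invariant map which is the identity on a closed Weyl chamber $\ft^*_+$. Integrality in $\ft^*$ refers to the weight lattice. We use three known results.

\vspace{2mm}

(A) \emph{Linearization} \cite[Corollary 2.6 and Proposition 3.4]{Zung}. Let $p\in P$ have isotropy group $G$. There is a slice $B$ through $p$, identified with an invariant open ball in $\fg^*$, over which $\Gamma$ is the coadjoint action groupoid $G\ltimes B$. Up to a gauge transformation by a $2$-form on $B$, it carries the standard symplectic form. If $M$ is a Hamiltonian $\Gamma$-space with momentum map $\mu$, then after the same gauge transformation $M_B=\mu^{-1}(B)$ is a Hamiltonian $G$-manifold with momentum map $\mu$. The spaces $B/G$ and $M_B/G$ are open in $P/\Gamma$ and $M/\Gamma$.

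\vspace{2mm}

(B) \emph{Action integrals} \cite[Subsection 3.1]{Zung}. Let $P_{\rm reg}$ be the open set of points with Abelian isotropy Lie algebra. Integration of the $2$-form of $\Gamma$ over cylinders swept out by loops in the isotropy tori defines a $\Gamma$-invariant lattice of local closed $1$-forms on $P_{\rm reg}$, which vanish on the orbits. On the regular part of a slice $B$, their primitives are the functions $\ell\circ\psi$ with $\ell$ integral. This construction involves only the identity components of the isotropy groups, so it does not use the coad-connectedness assumed in \cite[Section 3]{Zung}.

\vspace{2mm}

(C) \emph{Kirwan's theorem for proper momentum maps} \cite{Kirwan,HNP,LMTW,Sjamaar,Knop,BK}. Let $N$ be a connected Hamiltonian $G^0$-manifold whose momentum map $\mu$ is proper as a map to an invariant open ball $B\subset\fg^*$. Then $\Delta_N=\psi(\mu(N))$ is convex, and $\psi\circ\mu:N\to\Delta_N$ is open with connected fibers. Near each of its points, $\Delta_N$ coincides with a translate of a cone generated by finitely many weights.

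\vspace{2mm}

An {\bf action function} on an open subset of $P$ is a continuous function which, on $P_{\rm reg}$, is locally a primitive of one of the $1$-forms in (B). Near $p$, choose a local section of the submersion $s:t^{-1}(B)\to P$ through the unit at $p$, and compose it with $t$. This gives a submersion $r$ from a neighborhood of $p$ to $B$, which sends each point into its own orbit. The functions $\ell\circ\psi\circ r$ are action functions. The non-regular elements of $\fg^*$ have codimension at least $3$, so they do not disconnect any connected open set. Hence these are the only action functions on connected open subsets near $p$. It follows that action functions form a locally constant sheaf on $P$. The arrows of $\Gamma$ act on its germs, by (B) and continuity.

Let $M$ be a Hamiltonian $\Gamma$-space. Its {\bf transverse space} $\widehat M$ is the space of connected components of the fibers of $M/\Gamma\to P/\Gamma$, with the quotient topology \cite{Zung}. Assume that $M/\Gamma$ is compact and connected. Then $\mu$ is proper. Indeed, $M=\Gamma\cdot C$ for some compact set $C$, and for compact $K\subset P$ only a compact set of arrows goes from $\mu(C)$ to $K$. The rank of the isotropy groups is locally constant and constant on orbits. So, after discarding part of $P$, we may assume that it has a single value $n$.

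Let $\widetilde P$ be the space of germs of $n$-tuples of action functions whose differentials form a basis of the lattice in (B). It is a principal covering of $P$ with group $\Aff_n$, taken with the discrete topology. The groupoid $\Gamma$ acts on $\widetilde P$, and this action commutes with $\Aff_n$. Evaluation of germs gives a map $\Psi:\widetilde P\to\bbR^n$ which is $\Gamma$-invariant and $\Aff_n$-equivariant. Put $\widetilde M=M\times_P\widetilde P$. Let $\mathcal Y$ be the space of connected components of the fibers of $\widetilde M/\Gamma\to\widetilde P/\Gamma$. The map $\Psi$ induces a map on $\mathcal Y$, which we denote by the same letter.

\begin{prop}\label{prop:developed}
Let $Y$ be a connected component of $\mathcal Y$, and let $\Pi\subset\Aff_n$ be its stabilizer. \\
i) The affine span $E$ of $\Psi(Y)$ has rational direction. In integral affine coordinates on $E$, the triple $(Y,\Psi,\Pi)$ is a developed space, and $Y/\Pi=\widehat M$. \\
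ii) The map $\widetilde M/\Gamma\to\mathcal Y$ is open and has connected fibers. \\
iii) If the isotropy groups of $\Gamma$ are coad-connected, then $\Pi$ acts freely.
\end{prop}

\Proof. Take a slice $B$ as in (A), and identify $\ft^*$ with $\bbR^n$ by a basis of the weight lattice. There is a homomorphism $\epsilon:G\to GL(n,\bbZ)$ with finite image such that $\psi(g\xi)=\epsilon(g)\psi(\xi)$. It is trivial exactly when $G$ is coad-connected. Over $B$ we have $\widetilde P=B\times\Aff_n$, where $(\xi,a)$ stands for the germ of $a\circ\psi$ at $\xi$. The action of $G$ is
$$g\cdot(\xi,a)=(g\xi,\,a\,\epsilon(g)^{-1}).$$
So the part of $\widetilde P/\Gamma$ over $B/G$ is a disjoint union of copies of $B/\ker\epsilon=B\cap\ft^*_+$.

The part of $\widetilde M/\Gamma$ over $B/G$ is $(M_B\times\Aff_n)/G$. It is a disjoint union of open pieces, one for each $G$-orbit of pairs $(N,a)$, where $N$ is a connected component of $M_B$ and $a\in\Aff_n$. The piece of $(N,a)$ is $N/G'_N$, where $G'_N\supset G^0$ is the stabilizer of $N$ in $\ker\epsilon$. The map $\mu:N\to B$ is proper, so by (C) this piece maps openly onto $\Delta_N$ with connected fibers. Hence the part of $\mathcal Y$ over $B/G$ is a disjoint union of open sets homeomorphic to the sets $\Delta_N$, and $\Psi$ is given on each of them by $a$. This proves ii).

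Two points of $\mathcal Y$ over different points of $P/\Gamma$ are separated by $\Aff_n$-invariant open sets, since $P/\Gamma$ is Hausdorff. Two points over the same point lie in equal or disjoint pieces. The group $\Aff_n$ permutes the pieces, and the stabilizer of the piece of $(N,a)$ is contained in the finite group $a\,\epsilon(G)a^{-1}$. Therefore $\mathcal Y$ is Hausdorff and the action is proper. The action is free if all the $\epsilon$ are trivial, which proves iii).

Let $G_N$ be the stabilizer of $N$ in $G$. The part of $\mathcal Y/\Aff_n$ over $B/G$ is the disjoint union of the spaces $\Delta_N/\epsilon(G_N)$, taken over the $G$-orbits of components $N$. By (C), this is also the space of components of the fibers of $M_B/G\to B/G$. So $\mathcal Y/\Aff_n=\widehat M$. This space is compact and connected, and $\mathcal Y$ is locally connected. Hence $Y/\Pi=\widehat M$.

Finally, by (C), the image under $\Psi$ of a small neighborhood of a point of $Y$ spans an affine subspace with rational direction, and is open in a rational polyhedron of that subspace. The subspace is locally constant on $Y$, so it is equal to $E$. The group $\Pi$ preserves $E$ and the lattice of integer vectors parallel to $E$. This proves i). \QED

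The same local description shows that a connected component of $\widetilde P/\Gamma$ is a developed space with quotient $P/\Gamma$, whenever $P/\Gamma$ is compact and connected. Its charts are the sets $B\cap\ft^*_+$. By the boundary and the vertices of $\widehat M$ we mean the images of those of $Y$.

\subsection{Global convexity} \hfill

\begin{thm}\label{thm:momentum}
Let $M$ be a Hamiltonian space of a proper quasi-symplectic groupoid $\Gamma\rightrightarrows P$, such that $M/\Gamma$ is compact and connected. There are a rational polytope $\Delta\subset\bbR^k$, a normal covering $M'\to M$ of Hamiltonian $\Gamma$-spaces of degree at most $3^{k^2}$, and a $\Gamma$-invariant map $\Phi:M'\to\Delta$ with the following properties. \\
i) $\Phi$ is open and surjective, and $\Phi^{-1}(x)/\Gamma$ is connected for every $x\in\Delta$. \\
ii) The components of $\Phi$ are locally pull-backs of action functions under the momentum map. Every $\Gamma$-invariant function on $M'$ with this property is an affine function of $\Phi$. \\
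iii) There is a homeomorphism $\widehat{M'}\cong\Delta\times S$ over $\Delta$. Each $\{x\}\times S$ is a compact connected integral affine orbifold without boundary, and the boundary of $\widehat{M'}$ is $\partial\Delta\times S$.
\end{thm}

\Proof. Apply Theorem \ref{thm:structure} to the developed space of Proposition \ref{prop:developed}. Let $\widetilde M_Y\subset\widetilde M$ be the preimage of $Y$. It is a $\Gamma$-invariant principal covering of $M$ with group $\Pi$. Put $M'=\widetilde M_Y/\Pi'$. With the pulled back $2$-form and momentum map, this is a Hamiltonian $\Gamma$-space. The local description above gives $\widehat{M'}=Y/\Pi'$. Let $\Phi$ be the map induced by $\pi:Y\to\Delta$. Then iii) follows from Theorem \ref{thm:structure}, with $S=Y_{x_0}/\Pi'$.

The maps $M'\to M'/\Gamma\to\widehat{M'}\to\Delta$ are open and surjective, and the last two have connected fibers. Under an open surjection with connected fibers, the preimage of a connected set is connected. This proves i). It also shows that $\widetilde M_Y/\Gamma$ is connected.

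The components of $\pi$ are integral affine functions of $\Psi$ on $E$, and such functions extend to integral functions on $\bbR^n$. This gives the first claim in ii). For the second, lift the given function to $\widetilde M_Y$. Locally it is $\ell\circ\Psi$ for an affine function $\ell$ on $E$. This $\ell$ is unique, because the image of any nonempty open set spans $E$. So $\ell$ is locally constant and $\Gamma$-invariant, and therefore it is the same everywhere. Now $\ell\circ\Psi$ is $\Pi'$-invariant, so it attains a maximum on each fiber $Y_x$. These fibers have no boundary. Hence $\dif\ell$ vanishes on $W$, and $\ell\circ\Psi$ is an affine function of $\pi$. \QED

\begin{cor}\label{cor:semisimple}
In the situation of Theorem \ref{thm:momentum}, suppose that $\widehat M$ has a vertex. This holds in particular if the isotropy Lie algebra of $\Gamma$ at some point of $\mu(M)$ is semisimple. Then $\widehat M$ is the quotient of a convex polytope by a finite group.

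If moreover the isotropy groups of $\Gamma$ are coad-connected, then $\widehat M$ is itself a convex polytope, and the map $\widehat M\to P/\Gamma$ lifts to an affine embedding into the universal covering of $P/\Gamma$.
\end{cor}

\Proof. The Weyl chamber of a semisimple Lie algebra contains no line, and neither does any cone inside it. This gives the criterion for a vertex. Now apply Corollary \ref{cor:vertex} and Proposition \ref{prop:developed}. In the coad-connected case $\widehat M=Y$, and this space embeds in the covering $\widetilde P/\Gamma$ of $P/\Gamma$, because $\Psi$ is injective on it. A polytope is simply connected, so the embedding lifts to the universal covering. \QED

\Remark. Theorem 3.11 of \cite{Zung} proves convexity under any one of three hypotheses. The first is that the monodromy covering of $\widehat M$ is compact. The other two say that the monodromy covering of $P/\Gamma$ embeds in $\bbR^n$ with convex or closed image. Corollary \ref{cor:semisimple} shows that the first, which is a global condition, follows from a condition at a single point. Theorem \ref{thm:momentum} needs none of the three.

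\begin{cor}
In the situation of Theorem \ref{thm:momentum}, suppose that the isotropy groups are coad-connected. Suppose also that either $\dim S\leq2$, or $\Gamma$ has connected source fibers and $\pi_1(M)$ is virtually nilpotent. Then the universal covering of $\widehat M$ is affinely isomorphic to $\Delta\times\bbR^{\dim S}$.
\end{cor}

\Proof. If the source fibers are connected, then so is $\widetilde M_Y$, and $\Pi$ is a quotient of $\pi_1(M)$. In both cases Corollary \ref{cor:complete} applies. \QED

\Remark. Every closed connected integral affine manifold $X$ occurs as $S$. Indeed, let $\Lambda\subset T^*X$ be the lattice of integral covectors, and let the symplectic torus bundle $T^*X/\Lambda$ act on itself. Then $\widehat M=X$. So to replace $S$ by a quotient of $\bbR^{\dim S}$ in general, one would have to know that all such manifolds are complete.

\subsection{Orbit spaces and affine Dynkin diagrams} \hfill

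We now apply the structure theorem to the orbit space of the groupoid. The model example is the conjugation groupoid of a compact simply connected Lie group. Its orbit space is a Weyl alcove, and its isotropy Lie algebras are read off from the extended Dynkin diagram. The next theorem says that the walls of any compact orbit space fit together in this way, provided that twisted diagrams are allowed.

\begin{thm}\label{thm:alcove}
Let $\Gamma\rightrightarrows P$ be a proper quasi-symplectic groupoid such that $P/\Gamma$ is compact and connected. Let $Y$ be a connected component of $\widetilde P/\Gamma$, and let $\pi:Y\to\Delta$ be the map given by Theorem \ref{thm:structure}. There is a generalized Cartan matrix $A$, indexed by the facets of $\Delta$, with the following properties. \\
i) All the indecomposable blocks of $A$ are of affine type, and $\Delta$ is the product of the corresponding alcoves. \\
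ii) For $y\in Y$, the Cartan matrix of the isotropy Lie algebra at $y$ is the submatrix of $A$ indexed by the facets which contain $\pi(y)$.
\end{thm}

\Proof. A point $y\in Y$ determines an identification of $\bbR^n$ with the weight space $\ft^*$ of the isotropy group, under which the tangent cone at $y$ is the Weyl chamber. So each facet $F$ of $\Delta$ through $\pi(y)$ corresponds to a simple root, which is a vector in $\bbZ^n$, and to a simple coroot, which is an integral covector.

In the model $G\ltimes\fg^*$, the simple roots of the isotropy group at $\xi\in\ft^*_+$ are those simple roots of $G$ whose walls contain $\xi$. Hence the root and the coroot attached to $F$ are locally constant on $\pi^{-1}(F)$. This set is homeomorphic to $F\times Y_{x_0}$, which is connected, so they are constant. Let $a_F\in\bbR^k$ be the projection of the root. The coroot is the differential of an affine function $\ell_F$ on $\bbR^k$ which vanishes on $F$ and is nonnegative on $\Delta$. Define
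$$A_{FF'}=\dif\ell_F(a_{F'})\in\bbZ .$$
Then ii) holds by construction. In particular $A_{FF}=2$. Also, if two different facets $F$ and $F'$ meet, then $A_{FF'}\leq0$, and $A_{FF'}=0$ if and only if $A_{F'F}=0$.

To treat disjoint facets we use the classical argument for acute-angled polytopes (cf. \cite{Coxeter,Vinberg}). Fix $F'$ and put
$$p(x)=x-\tfrac12\,\ell_{F'}(x)\,a_{F'} .$$
This is a projection onto the hyperplane $\{\ell_{F'}=0\}$. If $F''\neq F'$ is a facet which meets $F'$, then for $x\in\Delta$ we have
$$\ell_{F''}(p(x))=\ell_{F''}(x)-\tfrac12\,\ell_{F'}(x)\,A_{F''F'}\geq0 .$$
These inequalities define $F'$ inside its hyperplane. Hence $p(\Delta)\subset F'$. Now let $F$ be disjoint from $F'$, and take $x\in F$. Then
$$0<\ell_F(p(x))=-\tfrac12\,\ell_{F'}(x)\,A_{FF'},$$
so $A_{FF'}<0$. Therefore $A$ is a generalized Cartan matrix.

Since $\Delta$ is compact, the covectors $\dif\ell_F$ span the dual of $\bbR^k$, and there are numbers $c_F>0$ such that $\sum_Fc_F\,\dif\ell_F=0$. Thus the transpose of each indecomposable block $A_J$ of $A$ annihilates the positive vector $(c_F)_{F\in J}$. By \cite[Theorem 4.3]{Kac}, each block is then of affine type, and this vector spans the kernel of its transpose.

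At a vertex of $\Delta$ at least $k$ facets meet. By ii), the corresponding submatrix of $A$ is of finite type, so it is invertible. Hence the vectors $a_F$ span $\bbR^k$. For each block $J$, the covector $\sum_{F\in J}c_F\,\dif\ell_F$ vanishes on all the $a_{F'}$, so it is zero. Consequently $\sum_{F\in J}c_F\ell_F$ is a positive constant $\lambda_J$.

Any linear relation between the $\dif\ell_F$ lies in the kernel of the transpose of $A$, so it is a combination of the relations just found. It follows that the functions $t_F=\ell_F$ identify $\bbR^k$ with the product of the hyperplanes $\{\sum_{F\in J}c_Ft_F=\lambda_J\}$. They identify $\Delta$ with the product of the simplices $\{t_F\geq0\}$ in these hyperplanes. In these coordinates the reflection $x\mapsto x-\ell_F(x)a_F$ is $t_{F'}\mapsto t_{F'}-A_{F'F}\,t_F$. This is the standard action of the affine Weyl group of each block on a hyperplane of positive level, and the simplex is its alcove. \QED

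\Remark. Crainic, Fernandes and Martínez Torres \cite{CFM} attach a Coxeter group to every Poisson or twisted Dirac manifold of proper type, by means of reflections on the universal covering of its leaf space. They find the affine Weyl group in the example of conjugacy classes. Theorem \ref{thm:alcove} shows that, for a compact orbit space, there are only finitely many walls in $Y$ and they always form an affine diagram. This holds whatever the fundamental group of the orbit space may be.

\subsection{Locally toric fibrations} \hfill

We end with an application which does not mention groupoids. Let $M$ be a closed connected symplectic manifold of dimension $2n$. A continuous surjection $p:M\to X$ onto a Hausdorff space is a {\bf locally toric fibration} if, over some neighborhood of each point of $X$, it is isomorphic to the momentum map of a symplectic toric manifold over an open subset of its polytope. These are the Lagrangian fibrations with only elliptic singularities. Action coordinates are locally unique up to $\Aff_n$, so $X$ is a compact integral affine manifold with convex boundary.

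\begin{cor}
Let $p:M\to X$ be a locally toric fibration. Some finite covering of $M$ has a Hamiltonian action of a torus $\bbT^k$ which preserves the fibers and is free exactly on the regular fibers. If one fiber of $p$ is a point, then $M$ is a symplectic toric manifold and $p$ is its momentum map.
\end{cor}

\Proof. Apply Theorem \ref{thm:structure} to the universal covering $Y$ of $X$, and pull $M$ back to $Y/\Pi'$. The $k$ components of $\pi$ are globally defined there, and locally they are part of a system of action coordinates. So they generate a Hamiltonian action of $\bbT^k$, which is locally the action of a subtorus of $\bbT^n$.

The stabilizer in $\bbT^n$ of a point over $y$ is the subtorus generated by the conormals of the facets through $y$. These conormals vanish on $W$, so the stabilizer lies in $\bbT^k$. Hence the action of $\bbT^k$ is free exactly over the interior of the base.

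A fiber which is a point lies over a vertex of $X$. In that case $X$ is a convex polytope by Corollary \ref{cor:vertex}. So $k=n$, and no covering is needed. \QED

\end{document}
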